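\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[leqno]{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\mov}{mov}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title[Full groups of minimal homeomorphisms are simple]{Full groups of minimal homeomorphisms\\ of the Cantor space are simple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the full group of a minimal homeomorphism of the Cantor space is simple. This settles a problem left open by Bezuglyi and Medynets and by Ibarluc\'ia and Melleray. The same holds for the closure of the full group, for minimal actions of all countable amenable groups, and for the automorphism group of every good measure. In these groups each element is a product of two commutators and a product of five involutions, and we determine up to a universal constant how fast a conjugacy class generates. The proof rests on decomposing balanced matrices into cycles.
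\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the normal subgroups of full groups on the Cantor space $X$. If a countable group $\Gamma$ acts on $X$, its \emph{full group} $[\Gamma]$ consists of all homeomorphisms $g$ such that $g(x)\in\Gamma x$ for every $x\in X$. For the action of $\ZZ$ generated by a homeomorphism $\varphi$ we write $[\varphi]$. Giordano, Putnam and Skau \cite{GPS99} showed that, for minimal $\varphi$, the abstract group $[\varphi]$ is a complete invariant of orbit equivalence.

Anderson \cite{And58} proved that $\Homeo(X)$ is simple. In ergodic theory, Fathi \cite{Fat78} proved the simplicity of the group of measure preserving transformations of $[0,1]$, and Eigen \cite{Eig81} that of the full group of an ergodic transformation. Less was known about $[\varphi]$. Its subgroup of elements with continuous orbit cocycle, the topological full group, maps onto $\ZZ$ \cite{GPS99} and has a simple commutator subgroup \cite{Mat06}. Bezuglyi and Medynets \cite{BM08} proved that the commutator subgroup of $[\varphi]$ is simple. Ibarluc\'ia and Melleray \cite{IM16} proved that $[\varphi]$ is topologically simple. Both papers left open whether $[\varphi]$ is simple, and to our knowledge the problem has remained open.

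When $\varphi$ is uniquely ergodic, the closure of $[\varphi]$ is the group $\Homeo(X,\mu)$ of homeomorphisms preserving the invariant measure $\mu$. The measures that occur here are the \emph{good} measures \cite{GW95,Aki05}. If $\Homeo(X,\mu)$ has a comeager conjugacy class, then each of its elements is a commutator, by the Baire category theorem. However, Doucha, Kwietniak, Malicki and Niemiec \cite{DKMN} showed that for many good measures there is not even a dense conjugacy class.

We use the method of \cite{DKMN} for a different purpose. There, the action of a homeomorphism on a clopen partition is recorded in a balanced matrix, the matrix is decomposed into cycles, and ultrahomogeneity realizes the cycles by a homeomorphism. We show that this works for full groups as well, and that it pushes an arbitrary element into an arbitrarily small clopen set at a fixed cost. Undefined terms are explained in Sections~\ref{sec:prelim} and~\ref{sec:comparison}.

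\begin{thmx}[see Corollary~\ref{cor:main}]\label{thm:A}
The following groups are simple:
\begin{itemize}
\item $[\varphi]$ and its closure, for every minimal homeomorphism $\varphi$ of $X$;
\item $[\Gamma]$ and its closure, for every minimal action on $X$ of a countable group $\Gamma$ that preserves a measure and has comparison;
\item $\Homeo(X,\mu)$, for every good measure $\mu$.
\end{itemize}
\end{thmx}

By a recent theorem of Glasner and Liu \cite{GL26}, the second item includes all minimal actions of countable amenable groups, free or not. The proof also gives uniform bounds.

\begin{thmx}[see Theorems~\ref{thm:width}, \ref{thm:rate} and~\ref{thm:bounded}]
Let $G$ be any of the groups in Theorem~\ref{thm:A}.
\begin{itemize}
\item Every element of $G$ is a product of two commutators and a product of five involutions. Three involutions suffice for elements without periodic points.
\item Let $f\in G\setminus\{\id\}$, and let $\delta$ be the infimum of $\mu(\{x: f(x)\ne x\})$ over all $G$-invariant measures $\mu$. Every element of $G$ is a product of at most $300/\delta$ conjugates of $f^{\pm1}$, and some element requires at least $1/\delta$ of them.
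\item Every action of $G$ by isometries on a metric space has bounded orbits.
\end{itemize}
\end{thmx}

The passage from small supports to commutators follows Fathi's infinite product argument \cite{Fat78}. In the measurable setting, a support is shrunk by passing to a first return map. On the Cantor space this is not enough, since an element may have a large set of periodic points that is not open, and since the supports must converge topologically. The cycle decomposition deals with both difficulties.

Section~\ref{sec:prelim} introduces the class of admissible groups and collects elementary facts about castles. In Section~\ref{sec:comparison} we check that the groups of Theorem~\ref{thm:A} are admissible. Section~\ref{sec:cycles} contains the cycle decomposition (Lemma~\ref{lem:cycles}) and the compression of supports (Corollary~\ref{cor:compress}). The bounds on commutators and involutions are obtained in Section~\ref{sec:width}. Simplicity and the remaining statements are deduced in Section~\ref{sec:normal}.

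\subsection*{Notation and terminology}
Throughout, $X$ is the Cantor space with a fixed compatible metric, and a measure means a Borel probability measure. A measure is \emph{full} if no nonempty open set is null. For $G\le\Homeo(X)$, let $M(G)$ be the compact set of $G$-invariant measures. The group $G$ is \emph{minimal} if all its orbits are dense. In that case its orbits are infinite and every measure in $M(G)$ is full. For a clopen set $U$, let $G_U$ be the group of those $g\in G$ that are the identity outside $U$. We put $\mov(g)=\{x:g(x)\neq x\}$ and $[a,b]=aba^{-1}b^{-1}$. The identity counts as an involution.

\section{Preliminaries}\label{sec:prelim}

\subsection{Admissible groups}
Let $G\le\Homeo(X)$. A homeomorphism $\psi\colon A\to B$ between clopen sets is a \emph{$G$-map} if every point of $A$ has a neighbourhood on which $\psi$ agrees with an element of $G$. We write $A\sim B$ if there is a $G$-map from $A$ onto $B$, and $A\preceq B$ if $A\sim A'$ for some clopen $A'\subseteq B$. The relation $\sim$ is an equivalence relation compatible with finite disjoint unions. Equivalent sets have the same measure for every $\mu\in M(G)$.

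\begin{definition}
The group $G$ is \emph{strongly full} if it contains every homeomorphism $g$ with the following two properties: $g(x)\in Gx$ for all $x$, and all but finitely many points have a neighbourhood on which $g$ agrees with an element of $G$.

It has \emph{cancellation} if $B\setminus A\sim B'\setminus A'$ whenever $A\subseteq B$ and $A'\subseteq B'$ are clopen sets with $A\sim A'$ and $B\sim B'$.

It is \emph{admissible} if it is minimal, strongly full and has cancellation.
\end{definition}

If $G$ is strongly full, then every $G$-map from $U$ onto $U$, extended by the identity, belongs to $G_U$. Suppose further that pairwise disjoint clopen sets $U_n$ \emph{converge} to a point $x\notin\bigcup_nU_n$, that is, each neighbourhood of $x$ contains all but finitely many of them. Given $g_n\in G_{U_n}$, the map equal to $g_n$ on $U_n$ and to the identity elsewhere is a homeomorphism, and it lies in $G$. So gluing defines a homomorphism
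\begin{equation}\label{eq:glue}
\prod_n G_{U_n}\longrightarrow G.
\end{equation}
If $G$ also has cancellation, then every $G$-map extends to an element of $G$. In particular, $A\preceq B$ implies that $uA\subseteq B$ for some $u\in G$.

\subsection{Castles}
In this subsection $G$ is minimal and strongly full, and $U$ is a nonempty clopen set.

A \emph{tower} of height $k$ consists of pairwise disjoint nonempty clopen sets $B_0,\dots,B_{k-1}$, its \emph{levels}, and $G$-maps $\psi_i\colon B_0\to B_i$ with $\psi_0=\id$. Its \emph{base} is $B_0$. A \emph{castle on $U$} is a finite family of towers whose levels partition $U$. The base of a castle is the union of the bases of its towers.

A permutation $\sigma$ of $\{0,\dots,k-1\}$ acts on a tower by $\psi_{\sigma(i)}\psi_i^{-1}$ on $B_i$. So a castle on $U$ with heights $k_1,\dots,k_m$ defines a homomorphism
\[S_{k_1}\times\dots\times S_{k_m}\to G_U.\]
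An element is \emph{elementary on $U$} if it lies in the image of such a homomorphism. It is \emph{even on $U$} if it is the image of a tuple of even permutations. Both properties are invariant under conjugation in $G_U$. The \emph{rotation} of a castle is the element given by $i\mapsto i+1\pmod k$ on each tower of height $k$.

A \emph{transposition} is an involution $t\in G$ such that $\mov(t)$ is the disjoint union of $A$ and $tA$ for some clopen set $A$.

\begin{lemma}\label{lem:elementary}
An element that is elementary on $U$ is the rotation of some castle on $U$, and it is a product of two transpositions from $G_U$. If it is even on $U$, then it is a commutator in $G_U$.
\end{lemma}
\begin{proof}
For the first claim, split each tower along the cycles of the corresponding permutation. The other claims hold because every finite permutation is a product of two involutions, and every even permutation is a commutator in the symmetric group \cite{Ore51}.
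\end{proof}

\begin{lemma}\label{lem:castle}
Let $V\subseteq U$ be a nonempty clopen set and let $N\geq1$. There is a castle on $U$ whose base is contained in $V$ and whose heights are odd and at least $N$.
\end{lemma}
\begin{proof}
We may take $N$ odd. The set $V$ contains $2N$ points of one orbit. Hence it contains pairwise disjoint nonempty clopen sets $D_0,\dots,D_{2N-1}$ with $G$-maps $\theta_j$ from $D_j$ onto $D_0$, where $\theta_0=\id$. By minimality and compactness, the rest of $U$ is a disjoint union of finitely many clopen sets $D_j$, $j\ge 2N$, with $G$-maps $\theta_j$ onto subsets of $D_0$.

Let $B$ be an atom of the algebra of subsets of $D_0$ generated by the sets $\theta_j(D_j)$. The sets $\theta_j^{-1}(B)$, for those $j$ with $B\subseteq\theta_j(D_j)$, form a tower. Together these towers form a castle on $U$, and each has at least $2N$ levels inside $V$. Split every tower of even height into two towers, one of which consists of $N$ of those levels. Finally, reorder the levels so that every tower starts inside $V$.
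\end{proof}

A clopen set $V\subseteq U$ is a \emph{section} for $g\in G_U$ in $U$ if for every $x\in U$ there is $k\ge0$ with $g^k(x)\in V$. We then write $g_V$ for the first return map of $g$ to $V$, extended by the identity.

\begin{lemma}\label{lem:section}
Let $V$ be a section for $g\in G_U$ in $U$. Then $g_V\in G_V$, and $gg_V^{-1}$ is elementary on $U$. If all return times to $V$ are odd, then $gg_V^{-1}$ is even on $U$.
\end{lemma}
\begin{proof}
By compactness, $U=\bigcup_{k=0}^{N}g^{-k}V$ for some $N$. Applying $g^N$ gives $U=\bigcup_{k=0}^Ng^kV$. Let $V_k$ be the clopen set of points of $V$ with first return time $k$. The towers $(V_k,gV_k,\dots,g^{k-1}V_k)$ with $V_k\ne\emptyset$ form a castle on $U$, and $g_V$ is a $G$-map from $V$ onto $V$. The rotation of this castle is $g_V^{-1}g$, which is conjugate to $gg_V^{-1}$ in $G_U$. Cycles of odd length are even permutations, and the last claim follows.
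\end{proof}

We also need the standard marker lemma.

\begin{lemma}\label{lem:marker}
Let $f\in\Homeo(X)$, and let $K$ be a clopen set such that $f^j(x)\ne x$ for $x\in K$ and $1\le j\le N$. There is a clopen set $V\subseteq K$ such that $V,fV,\dots,f^NV$ are pairwise disjoint and $K\subseteq\bigcup_{|j|\le N}f^jV$.
\end{lemma}
\begin{proof}
Write $K=O_1\cup\dots\cup O_n$, where each $O_i$ is clopen and disjoint from $f^jO_i$ for $1\le j\le N$. Put $V_0=\emptyset$ and
\[V_i=V_{i-1}\cup\Bigl(O_i\setminus\bigcup_{|j|\le N}f^jV_{i-1}\Bigr).\]
Then $V=V_n$ is as required.
\end{proof}

\section{Comparison implies cancellation}\label{sec:comparison}

A group $G\le\Homeo(X)$ has \emph{comparison} if $A\preceq B$ for all clopen sets $A,B$ such that $B\neq\emptyset$ and $\mu(A)<\mu(B)$ for every $\mu\in M(G)$. An action has comparison if its image in $\Homeo(X)$ does. Minimal $\ZZ$-actions have comparison by Glasner and Weiss \cite[Lemma 2.5]{GW95}. Glasner and Liu \cite[Theorem A]{GL26} proved that every minimal action of a countable amenable group on $X$ has comparison. We use the latter result only to include amenable groups among the examples.

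The next argument is due to Glasner and Weiss \cite[Proposition 2.6]{GW95} in the case $G=[\varphi]$.

\begin{proposition}\label{prop:GW}
Let $G$ be minimal and strongly full, with comparison and with $M(G)\neq\emptyset$. Then clopen sets $A,B$ satisfy $A\sim B$ if and only if $\mu(A)=\mu(B)$ for all $\mu\in M(G)$. In particular, $G$ is admissible.
\end{proposition}
\begin{proof}
Suppose that $A$ and $B$ have the same measure for every $\mu\in M(G)$. After removing $A\cap B$ we may assume that they are disjoint. Invariant measures are full, so we may also assume that both sets are nonempty. Pick $a\in A$ and $b\in B\cap Ga$. We construct decreasing clopen neighbourhoods $A_n$ of $a$ and $B_n$ of $b$, starting with $A_0=A$ and $B_0=B$, such that
\[A_n\setminus A_{n+1}\sim B_n\setminus B_{n+1}.\]
This ensures that $\mu(A_n)=\mu(B_n)$ for all $n$ and all $\mu\in M(G)$.

For even $n$, choose $A_{n+1}\subseteq A_n$ of diameter less than $2^{-n}$. Choose a clopen neighbourhood $B'\subseteq B_n$ of $b$ that some element of $G$ maps onto a proper subset of $A_{n+1}$. Then $\mu(A_n\setminus A_{n+1})<\mu(B_n\setminus B')$ for all $\mu\in M(G)$. By comparison, $A_n\setminus A_{n+1}\sim D$ for some clopen $D\subseteq B_n\setminus B'$. Put $B_{n+1}=B_n\setminus D$. For odd $n$, exchange the roles of the two sides.

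The sets $A_n$ shrink to $a$ and the sets $B_n$ shrink to $b$. So the $G$-maps obtained above, together with $a\mapsto b$, form a homeomorphism $\psi\colon A\to B$. The involution equal to $\psi$ on $A$, to $\psi^{-1}$ on $B$ and to the identity elsewhere belongs to $G$, because $G$ is strongly full. Thus $A\sim B$. The converse is clear, and cancellation follows by subtracting measures.
\end{proof}

A full nonatomic measure $\mu$ is \emph{good} if, for clopen sets with $\mu(A)<\mu(B)$, some clopen subset of $B$ has measure $\mu(A)$. A full measure $\mu$ is \emph{ultrahomogeneous} if every measure preserving bijection between the cells of two clopen partitions is induced by an element of $\Homeo(X,\mu)$. Good measures are ultrahomogeneous \cite[Theorem 3.4]{DKMN}.

\begin{proposition}\label{prop:examples}
\begin{enumerate}[\upshape(a)]
\item Let a countable group $\Gamma$ act minimally on $X$, with comparison and with an invariant measure. Then $[\Gamma]$ and its closure are admissible, preserve a measure and have comparison.
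\item If $\mu$ is ultrahomogeneous and $\Homeo(X,\mu)$ is minimal, then $\Homeo(X,\mu)$ is admissible.
\item If $\mu$ is good, then $\Homeo(X,\mu)$ is admissible and has comparison.
\end{enumerate}
\end{proposition}
\begin{proof}
We use the following observation. A homeomorphism preserves $\mu$ if it agrees with a $\mu$-preserving homeomorphism on each piece of a countable Borel partition. It follows that the group of all homeomorphisms preserving each member of a given set of measures is strongly full. It also follows that $M([\Gamma])=M(\Gamma)$.

(a) Let $H$ be the closed group of all homeomorphisms preserving every $\mu\in M(\Gamma)$. Then $[\Gamma]\le H$ and $M(H)=M(\Gamma)$. Both groups are minimal and strongly full, and both inherit comparison from $\Gamma$. So Proposition~\ref{prop:GW} applies to them.

It remains to see that $[\Gamma]$ is dense in $H$. Let $h\in H$ and let $P$ be a clopen partition of $X$. By Proposition~\ref{prop:GW}, there is a $[\Gamma]$-map from $p$ onto $hp$ for each $p\in P$. Their union is an element of $[\Gamma]$ that acts on $P$ as $h$ does.

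(b) By ultrahomogeneity, $A\sim B$ if and only if $\mu(A)=\mu(B)$. This gives cancellation.

(c) By goodness and ultrahomogeneity, $\mu(A)<\mu(B)$ implies $A\preceq B$, which gives comparison. Every point has clopen neighbourhoods of arbitrarily small measure, so its orbit meets every nonempty clopen set. Now apply (b).
\end{proof}

\section{Cycles and compression}\label{sec:cycles}

\emph{For the rest of the paper $G$ is an admissible group and $U$ is a nonempty clopen set.}

Given $g\in G_U$ and a clopen partition $P$ of $U$, consider the matrix whose $(p,p')$ entry is the $\sim$-class of $p\cap g^{-1}p'$. Row $p$ and column $p$ both add up to the class of $p$, so the matrix is balanced. It does not change when $g$ is multiplied by an element preserving every cell of $P$. The matrix of an elementary element is a sum of cycle matrices. The next lemma is therefore the counterpart of the cycle decomposition in \cite[Lemma 4.1 and Corollary 4.2]{DKMN}. There the entries are real numbers, and one subtracts the least weight along a cycle. Our entries need not be comparable, so we eliminate one cell at a time.

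\begin{lemma}\label{lem:cycles}
Let $g\in G_U$, and let $P$ be a clopen partition of $U$. There is $h\in G_U$ such that $hp=p$ for all $p\in P$ and $gh$ is even on $U$.
\end{lemma}
\begin{proof}
We first make $gh$ elementary, by induction on $|P|$. If $|P|=1$, take $h=g^{-1}$. Otherwise fix $p\in P$ and put
\[U'=U\setminus p,\qquad F=p\cap gp,\qquad W=U\setminus F.\]
The map $g^{-1}$ sends $F$ onto $p\cap g^{-1}p$. By cancellation there is a $G$-map $\alpha$ from $p\setminus F$ onto $p\setminus g^{-1}p$. Let $h_1\in G_p$ be equal to $g^{-1}$ on $F$ and to $\alpha$ on $p\setminus F$.

The element $g_1=gh_1$ fixes $F$ pointwise and maps $p\setminus F$ into $U'$. So $g_1\in G_W$, and $U'$ is a section for $g_1$ in $W$. Let $k=(g_1)_{U'}$. By induction there is $h_2\in G_{U'}$, preserving each cell of $P\setminus\{p\}$, such that $kh_2$ is the rotation of a castle on $U'$. Let $B$ be the base of this castle, and put $h=h_1h_2$.

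Since $h_2$ is the identity on $p$, the element $gh=g_1h_2$ also fixes $F$ pointwise and maps $p\setminus F$ into $U'$. Its first return map to $U'$ is $kh_2$. Therefore $B$ is a section for $gh$ in $W$, and the first return map of $gh$ to $B$ is the identity. By Lemma~\ref{lem:section}, $gh$ is elementary on $W$. If $F\neq\emptyset$, add it as a tower of height one. This shows that $gh$ is elementary on $U$ and completes the induction.

We now correct the parity. Write $q=gh$ as the rotation of a castle on $U$. Cut the towers so that each base lies in a single cell of $P$. Consider one tower, with base $C$ and height $l$. By Lemma~\ref{lem:castle} there is a castle on $C$ with all heights at least $2$. For each tower $(Z_0,\dots,Z_{n-1})$ of the latter castle, with maps $\psi_j$, the sets
\[q^iZ_j\qquad(0\le i<l,\ 0\le j<n)\]
with the maps $q^i\psi_j$ form a tower. On it, $q$ acts by the permutation $(i,j)\mapsto(i+1\bmod l,\,j)$. Whenever this permutation is odd, multiply $h$ on the right by the transposition of the levels $Z_0$ and $Z_1$. These transpositions preserve every cell of $P$, and after all the corrections $gh$ is even on $U$.
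\end{proof}

\begin{proposition}\label{prop:qs}
Fix a castle on $U$. Every $g\in G_U$ can be written as $g=qs$, where $q$ is even on $U$ and $s\in G_U$ maps each level of the castle onto the same set as the rotation does.
\end{proposition}
\begin{proof}
Let $c$ be the rotation and let $P$ be the partition into levels. Lemma~\ref{lem:cycles} gives $h$ preserving every level such that $q=gc^{-1}h$ is even on $U$. Put $s=h^{-1}c$.
\end{proof}

\begin{corollary}\label{cor:compress}
Let $V\subseteq U$ be a nonempty clopen set. Every $g\in G_U$ can be written as $g=qr\rho$, where $q$ and $r$ are even on $U$ and $\rho\in G_V$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:castle}, there is a castle on $U$ with odd heights and with base $B\subseteq V$. Write $g=qs$ as in Proposition~\ref{prop:qs}. Then $B$ is a section for $s$ in $U$, and the return times are the heights of the castle. By Lemma~\ref{lem:section} we can take $\rho=s_B$ and $r=s\rho^{-1}$.
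\end{proof}

\section{Commutators and involutions}\label{sec:width}

The number of factors in Corollary~\ref{cor:compress} does not depend on $V$. This lets us run Fathi's argument \cite{Fat78}.

\begin{proposition}\label{prop:first}
Every element of $G_U$ is a product of $6$ commutators in $G_U$, and a product of $12$ involutions from $G_U$.
\end{proposition}
\begin{proof}
Choose pairwise disjoint nonempty clopen sets $V_1,V_2,\ldots\subseteq U$ converging to a point that lies in none of them. Put $U_0=U$ and $U_n=V_n\cup V_{n+1}$ for $n\ge1$.

Let $g_0\in G_U$. Given $g_n\in G_{U_n}$, apply Corollary~\ref{cor:compress} to $V_{n+1}\subseteq U_n$. We obtain $g_{n+1}\in G_{V_{n+1}}\le G_{U_{n+1}}$ such that
\[w_n=g_ng_{n+1}^{-1}\]
is a product of two elements that are even on $U_n$. By Lemma~\ref{lem:elementary}, $w_n$ is a product of two commutators in $G_{U_n}$ and a product of four involutions from $G_{U_n}$.

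The sets $U_1,U_3,U_5,\dots$ are pairwise disjoint and converge to a point outside their union. So $w_1,w_3,w_5,\dots$ glue to an element $w'\in G_U$. Since \eqref{eq:glue} is a homomorphism, $w'$ is again a product of two commutators and a product of four involutions in $G_U$. The same holds for the element $w''$ glued from $w_2,w_4,w_6,\dots$.

For $n\ge1$, the element $w_n$ equals $g_n$ on $V_n$ and $g_{n+1}^{-1}$ on $V_{n+1}$. Consequently $w'w''$ equals $g_1$ on $V_1$ and is the identity everywhere else. Hence $g_0=w_0g_1=w_0w'w''$.
\end{proof}

We lower these bounds by spreading the factors of a return map along a tall tower. The first lemma is modelled on Ryzhikov's theorem on three involutions in measurable full groups \cite{Ryz93}.

\begin{lemma}\label{lem:three}
Suppose that $s\in G_U$ has a section $V$ in $U$ such that $V,sV,\dots,s^{24}V$ are pairwise disjoint. Then $s$ is a product of three involutions from $G_U$.
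\end{lemma}
\begin{proof}
By Proposition~\ref{prop:first}, $s_V=\sigma_1\sigma_2\cdots\sigma_{12}$ with involutions $\sigma_j\in G_V$. Let $t$ be the transposition that exchanges
\[s^{2j-1}(x)\quad\text{and}\quad s^{2j}\sigma_j(x)\qquad(x\in V,\ 1\le j\le12)\]
and fixes all other points. Then, for $x\in V$ and $1\le j\le 12$,
\[st\bigl(s^{2j}(x)\bigr)=s^{2j}\sigma_j(x),\qquad st\bigl(s^{2j-1}(x)\bigr)=s^{2j+1}\sigma_j(x).\]
The first formula shows that $st$ restricts to an involution of $E=\bigcup_{j=1}^{12}s^{2j}V$.

By the second formula, the $st$-orbit of $x\in V$ passes through $sV,s^3V,\dots,s^{23}V$ and arrives at $s^{25}\sigma_{12}\cdots\sigma_1(x)$. From there it follows $s$ until it enters $V$, which happens at $s_V\sigma_{12}\cdots\sigma_1(x)=x$. Every point of $U\setminus E$ likewise reaches $V$ under $st$. By Lemmas~\ref{lem:section} and~\ref{lem:elementary}, the restriction of $st$ to $U\setminus E$ is a product of two involutions from $G_{U\setminus E}$.

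Combining one of them with the involution of $E$, we see that $st$ is a product of two involutions from $G_U$. Finally, $s=(st)t$.
\end{proof}

The second lemma uses a covering argument in the style of Culler \cite{Cul81}.

\begin{lemma}\label{lem:one}
Let $n\ge11$ be odd. Suppose that $s\in G_U$ and that $U$ is the disjoint union of clopen sets $B,sB,\dots,s^{n-1}B$. Then $s$ is a commutator in $G_U$.
\end{lemma}
\begin{proof}
Let $F$ be the free group on $a,b$. View it as the fundamental group of a torus with one boundary circle, the boundary being represented by $w=[a,b]$. An $n$-cycle is an even permutation, hence a commutator in $S_n$. So $F$ acts on an $n$-element set in such a way that $w$ acts as an $n$-cycle. If $\Lambda$ is the stabilizer of a point, then $F=\bigsqcup_{i=0}^{n-1}w^i\Lambda$.

The covering surface corresponding to $\Lambda$ is connected and orientable. It has Euler characteristic $-n$ and one boundary circle, represented by $w^n$. Its genus is therefore $m=(n+1)/2\ge6$. Thus $\Lambda$ has a free basis $a_1,b_1,\dots,a_m,b_m$ with $w^n=[a_1,b_1]\cdots[a_m,b_m]$.

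The map $s^n$ preserves $B$. By Proposition~\ref{prop:first}, its restriction to $B$ is a product of $m$ commutators in $G_B$. Hence there is a homomorphism $\theta\colon\Lambda\to G_B$ such that $\theta(w^n)=s^n$ on $B$. Consider the induced action of $F$ on $U$, given by
\[\gamma\cdot s^i(x)=s^j\bigl(\theta(\lambda)(x)\bigr)\qquad\text{if }\gamma w^i=w^j\lambda,\]
where $x\in B$, $\lambda\in\Lambda$ and $0\le i,j<n$. Every $\gamma\in F$ acts by a $G$-map, so we get a homomorphism $F\to G_U$. It sends $w=[a,b]$ to $s$.
\end{proof}

\begin{theorem}\label{thm:width}
Every element of $G_U$ is a product of two commutators in $G_U$, and a product of five involutions from $G_U$. Every element of $G$ with no periodic point of period at most $24$ is a product of three involutions.
\end{theorem}
\begin{proof}
Take a castle on $U$ whose heights are odd and at least $25$, and write $g\in G_U$ as $qs$ using Proposition~\ref{prop:qs}. By Lemma~\ref{lem:elementary}, $q$ is a commutator and a product of two involutions. Lemma~\ref{lem:three}, applied to the base of the castle, shows that $s$ is a product of three involutions.

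The element $s$ preserves the union of the levels of each tower, and Lemma~\ref{lem:one} shows that it is a commutator on each such union. These unions are disjoint, so $s$ is a commutator in $G_U$.

For the last claim, apply Lemma~\ref{lem:marker} with $K=X$ and $N=24$. The resulting set is a section in $X$ as required in Lemma~\ref{lem:three}.
\end{proof}

\begin{remark}
A product of two involutions is conjugate to its inverse. So three involutions are necessary for every minimal homeomorphism that is not conjugate to its inverse. We do not claim that the bounds two and five are optimal.
\end{remark}

\section{Normal subgroups}\label{sec:normal}

We begin with the classical double commutator argument; see \cite{Hig54}.

\begin{lemma}\label{lem:double}
Let $f\in G$, and let $V$ be a nonempty clopen set with $fV\cap V=\emptyset$. Every element of $G_V$ is a product of eight elements of the form $uf^{\pm1}u^{-1}$ with $u\in G_V$.
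\end{lemma}
\begin{proof}
Let $a,b\in G_V$. The element $fa^{-1}f^{-1}$ lies in $G_{fV}$, so it commutes with $b$. Hence
\[[a,b]=[[a,f],b]=(afa^{-1})\,f^{-1}\,(bfb^{-1})\,\bigl((ba)f^{-1}(ba)^{-1}\bigr).\]
Now apply Theorem~\ref{thm:width} to $G_V$.
\end{proof}

\begin{lemma}\label{lem:fragment}
For every nonempty clopen set $V$ there are $u_1,\dots,u_n\in G$ such that
\[G=(u_1G_Vu_1^{-1})\cdots(u_nG_Vu_n^{-1}).\]
\end{lemma}
\begin{proof}
Choose disjoint nonempty clopen sets $V',V''\subseteq V$. By minimality and compactness, there is a clopen partition $P$ of $X$ such that $p\preceq V'$ and $p\preceq V''$ for all $p\in P$. Then $p\cup p'\preceq V$ for all $p,p'\in P$. So each group $G_{p\cup p'}$ is contained in a conjugate of $G_V$. Let $\Pi$ be the product set of these groups, taken over all $(p,p')\in P\times P$ in a fixed order. It suffices to show that $G=\Pi^3$.

An element preserving each cell of $P$ lies in $\Pi$. So does every transposition $t$. Indeed, suppose that $t$ exchanges $A$ and $tA$. Then $t$ is the product of the commuting transpositions that exchange $A\cap p\cap tp'$ with its image under $t$, and such a factor belongs to $G_{p\cup p'}$. By Lemmas~\ref{lem:cycles} and~\ref{lem:elementary}, every element of $G$ is a product of two transpositions and an element preserving each cell.
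\end{proof}

For $f\in G\setminus\{\id\}$, let $\nu(f)$ be the least $n$ such that every element of $G$ is a product of at most $n$ conjugates of $f^{\pm1}$. Put $\nu(f)=\infty$ if there is no such $n$.

\begin{theorem}\label{thm:simple}
Every admissible group $G$ is simple. Moreover, $\nu(f)<\infty$ for all $f\in G\setminus\{\id\}$.
\end{theorem}
\begin{proof}
Choose a nonempty clopen set $V$ with $fV\cap V=\emptyset$, and combine Lemmas~\ref{lem:double} and~\ref{lem:fragment}.
\end{proof}

Together with Proposition~\ref{prop:examples} and the comparison theorems quoted in Section~\ref{sec:comparison}, this gives Theorem~\ref{thm:A}.

\begin{corollary}\label{cor:main}
\begin{enumerate}[\upshape(a)]
\item If a minimal action of a countable group $\Gamma$ on $X$ preserves a measure and has comparison, then $[\Gamma]$ and its closure are simple. This applies to every minimal action of $\ZZ$, and more generally of a countable amenable group.
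\item The group $\Homeo(X,\mu)$ is simple for every good measure $\mu$. More generally, it is simple whenever it is minimal and $\mu$ is ultrahomogeneous.
\end{enumerate}
\end{corollary}

In the presence of comparison, $\nu(f)$ is governed by the measure of $\mov(f)$.

\begin{theorem}\label{thm:rate}
Assume that $G$ has comparison and $M(G)\ne\emptyset$. Let $f\in G\setminus\{\id\}$ and $\delta=\inf_{\mu\in M(G)}\mu(\mov(f))$. Then $\delta>0$ and
\[\frac1\delta\le\nu(f)\le\frac{300}\delta.\]
\end{theorem}
\begin{proof}
Finitely many translates of the open set $\mov(f)$ cover $X$, so $\delta>0$. The rotation of a castle on $X$ with all heights at least $2$ has no fixed points. If it is a product of $n$ conjugates of $f^{\pm1}$, then $1\le n\,\mu(\mov(f))$ for every $\mu\in M(G)$. This proves the lower bound.

The set $\mov(f)$ is an increasing union of clopen sets. By compactness of $M(G)$, one of these sets $K$ satisfies $\mu(K)>3\delta/4$ for all $\mu\in M(G)$. Lemma~\ref{lem:marker} with $N=1$ gives a clopen set $V$ such that $fV\cap V=\emptyset$ and $\mu(V)>\delta/4$ for all $\mu\in M(G)$.

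Let $m=\lceil8/\delta\rceil$, and let $t\neq\id$ be a transposition exchanging $A$ and $tA$. Take a castle on $A$ with all heights at least $m$. Distribute its levels among $m$ sets $A_1,\dots,A_m$, so that each set receives at most $\lceil k/m\rceil\le 2k/m$ levels from each tower of height $k$. Since $\mu(A)\le1/2$, for all $\mu\in M(G)$ we have
\[\mu(A_j\cup tA_j)\le\frac4m\,\mu(A)\le\frac2m\le\frac\delta4<\mu(V).\]
By comparison, $A_j\cup tA_j\preceq V$. So $t$ is a product of $m$ transpositions, each conjugate to an element of $G_V$.

By Corollary~\ref{cor:compress} and Lemma~\ref{lem:elementary}, every element of $G$ is a product of four transpositions and an element of $G_V$. Since $m\le9/\delta$ and $\delta\le1$, Lemma~\ref{lem:double} yields $\nu(f)\le8(4m+1)\le296/\delta$.
\end{proof}

The last result is known as the strong Bergman property. Its proof uses a diagonal argument of the kind found in \cite{Ber06,DG05}.

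\begin{theorem}\label{thm:bounded}
Every action of an admissible group $G$ by isometries on a metric space has bounded orbits.
\end{theorem}
\begin{proof}
Fix a point $y$ of the metric space and put $\ell(g)=d(gy,y)$. The function $\ell$ is symmetric and subadditive. Choose pairwise disjoint nonempty clopen sets $V_1,V_2,\dots$ converging to a point outside their union.

We claim that, for some $n$, every $a\in G_{V_n}$ agrees on $V_n$ with some $w\in G$ such that $\ell(w)\le n$. Otherwise choose a counterexample $a_n$ for each $n$, and glue the $a_n$ to an element $w\in G$ using \eqref{eq:glue}. Any $n\ge\ell(w)$ then gives a contradiction.

Fix $n$ as in the claim. Choose $f\in G_{V_n}\setminus\{\id\}$, which exists by Lemma~\ref{lem:castle}, and a nonempty clopen set $V\subseteq V_n$ with $fV\cap V=\emptyset$. If $a\in G_V$ and $w$ is given by the claim, then $a^{-1}w$ is the identity on $V_n$, so it commutes with $f$. Hence $af^{\pm1}a^{-1}=wf^{\pm1}w^{-1}$, and
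\[\ell(af^{\pm1}a^{-1})\le2n+\ell(f).\]
By Lemma~\ref{lem:double}, $\ell$ is bounded on $G_V$. By Lemma~\ref{lem:fragment}, it is bounded on $G$.
\end{proof}

\end{document}
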